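\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}[1]{\|#1\|_{\mathcal{J}_2}}
\newcommand{\oS}[1]{\overline{S_{#1}}}

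\begin{document}
\title{The Central Limit Theorem for determinantal point processes with integrable kernels: all Gaussian limits, a one-point criterion and the speed of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study determinantal point processes on the line given by projections with integrable kernels. The class contains the sine, Airy and Bessel processes and all orthogonal polynomial ensembles. We find all Gaussian limits of their additive functionals: a nonzero limit variance is the Szeg\H{o} variance of an arc of the projective line, and convergence of the variances to it already forces the Central Limit Theorem. We then show that the limit law can be read off from the one-point function. If the intensity is large and locally almost uniform on an arc, and small outside it, the Central Limit Theorem holds with a polynomial rate in the Kolmogorov--Smirnov metric. On several intervals the limit is the sum of a Gaussian and an independent discrete Gaussian. No asymptotics of the kernel off the diagonal are needed.
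\end{abstract}

\section{Introduction}
Let $\mu$ be a Radon measure on $\R$, and let $P$ be a locally trace class orthogonal projection in $L_2(\mu)$ with a real kernel $K$. We call $P$ \emph{integrable} if almost everywhere
\begin{equation}\label{integrable}
(x-y)K(x,y)=A(x)B(y)-B(x)A(y)
\end{equation}
for some real $A,B\in L_2((1+x^2)^{-1}d\mu)$. Examples are the sine, discrete sine, Airy and Bessel kernels, and the Christoffel--Darboux kernels of any measure with finite moments. By the Macchi--Soshnikov theorem \cite{So1}, $P$ defines a determinantal measure $\mathbb P_P$ on configurations $X\subset\R$. We write $\rho_P$ for its intensity, so that $\rho_P(I)$ is the expected number of particles in $I$. We write $S_f=\sum_{x\in X}f(x)$ for an additive functional and put $\oS f=S_f-\E_PS_f$.

In many examples $\oS f$ becomes Gaussian, without normalization, as the density of particles grows. For the sine process this is the continuous Strong Szeg\H{o} Theorem, see \cite{So2}. The Bessel process was treated by Basor and Ehrhardt \cite{BE} and the Airy process by Basor and Widom \cite{BW}. Gorbunov \cite{G1} found an exact formula for the remainder in the Bessel case and deduced the bound $O(1/\ln R)$ for the Kolmogorov--Smirnov distance, where $R$ is the dilation parameter. He later treated the confluent hypergeometric kernel \cite{G2}. For the sine process Bufetov \cite{Bu2} obtained $O(1/\ln R)$ for smooth functions and $O(1/R)$ for holomorphic ones. Each of these proofs uses a transform which diagonalizes the particular kernel.

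For orthogonal polynomial ensembles the theorem goes back to Johansson \cite{J}. His method of loop equations requires a smooth potential, see \cite{BL,LLW}. Breuer and Duits \cite{BD1,BD2} and Liu \cite{Li} start instead from asymptotics of the recurrence coefficients. Lambert \cite{La} starts from quantitative asymptotics of the kernel, and points out that the general mechanism behind the universality of the fluctuations is not understood. When the particles occupy several intervals, a discrete Gaussian term appears. It was predicted by Bonnet, David and Eynard \cite{BDE} and established for regular analytic potentials in \cite{Pa,Sh,BG}.

In this paper we treat the whole class \eqref{integrable} at once. We determine, with no further hypotheses, which Gaussian limits can occur and when they do. We then show that the one-point function alone yields the Central Limit Theorem, a polynomial speed of convergence, and the discrete Gaussian law. The mechanism is an extremal property. The variance of $\sum(x-z)^{-1}$ never exceeds its Szeg\H{o} value, a locally uniform intensity makes it almost extremal, and almost extremality survives multiplicative perturbations of the process.

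Several ingredients come from elsewhere. Differentiation of the Laplace transform along a perturbation is Johansson's device \cite{J}. Multiplicative perturbations of projections were studied by Bufetov \cite{Bu1}, and the relation of \eqref{integrable} to division by $x-z$ by Bufetov and Romanov \cite{BR}. The matrix $M$ below is a version of the Weyl matrix, and our use of its argument follows the theory of reflectionless operators, see Remling \cite{Re}. Lemma \ref{KP} is a commutator inequality of the Kato--Putnam type \cite{Ka}. Formula \eqref{k3} is an instance of the determinantal formulae of Berg\`ere and Eynard \cite{BeE}.

\section{Statement of the results}
Identify $\R\cup\{\infty\}$ with the unit circle $\T$ by $\zeta(x)=(x-i)/(x+i)$. Normalized arc length becomes $d\p=dx/(\pi(1+x^2))$. Fix $s\in(1/2,1]$ and let $H_s$ be the Sobolev space of the circle. It contains the compactly supported functions from $H_s(\R)$ and the functions $r_z(x)=(x-z)^{-1}$, $z\notin\R$. Put
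\[
\V_P(f,g)=\frac12\iint(f(x)-f(y))(g(x)-g(y))K(x,y)^2d\mu(x)d\mu(y),\qquad \V_P(f)=\V_P(f,\bar f).
\]
For $f\in C_c^\infty(\R)$ this is the variance of $S_f$. We set $\oS 1=0$. The space $\C+C_c^\infty(\R)$ is dense in $H_s$, so the next statement defines $\oS f$ for all $f\in H_s$ by continuity.

\begin{proposition}\label{universal}
There is a constant $C_s$ such that for every integrable $P$ and every real $f\in H_s$
\[
\V_P(f)\le C_s\|f\|_{H_s}^2,\qquad \ln\E_Pe^{\oS f}\le C_s\|f\|_{H_s}^2.
\]
\end{proposition}
In particular, the moments and exponential moments of $\oS f$ are continuous in $f\in H_s$, uniformly in $P$.

By an \emph{arc} we mean either $\T$ or a closed subarc of positive length. If $E=\T$, put $m_E=i$. Otherwise let $m_E$ be the principal square root of the M\"obius automorphism of the upper half-plane which maps $E$ onto $[-\infty,0]$ and has modulus one at $i$. The \emph{Szeg\H{o} variance} of $E$ is
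\[
\V_E(f)=\frac1{8\pi^2}\iint_{E^2}\left|\frac{f(x)-f(y)}{x-y}\right|^2\left(\left|\frac{m_E(x)}{m_E(y)}\right|+\left|\frac{m_E(y)}{m_E(x)}\right|\right)dx\,dy.
\]
For the line, for $[0,\infty]$ and for $[-1,1]$ the last factor equals, respectively,
\[
2,\qquad \frac{x+y}{\sqrt{xy}},\qquad\frac{2(1-xy)}{\sqrt{(1-x^2)(1-y^2)}}.
\]
These are the known limit variances for the sine process, the Bessel process and one-cut unitary ensembles. Up to a M\"obius map there are no others.

\begin{theorem}\label{classification}
Let $P_n$ be integrable projections in arbitrary spaces $L_2(\mu_n)$. Assume that $\V_{P_n}(f)\to\V_\infty(f)$ for all $f\in C_c^\infty(\R)$, and that $\V_\infty\not\equiv0$. The following are equivalent.

1. For every real $f\in C_c^\infty(\R)$ the law of $\oS f$ converges to a Gaussian law, possibly degenerate.

2. For every real $f\in C_c^\infty(\R)$ the third and fourth cumulants of $S_f$ tend to zero.

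3. $\V_\infty=\V_E$ for some arc $E$.

\noindent If these conditions hold, then
\begin{equation}\label{szego}
\E_{P_n}e^{\oS f}\to e^{\V_E(f)/2}\quad\text{for all real }f\in H_s.
\end{equation}
\end{theorem}
By Proposition \ref{universal} the variances always converge along a subsequence, so the theorem applies to any sequence of integrable processes.

We pass to the one-point criterion. Let $E$ be a finite union of disjoint arcs, and let $E^\delta$ be its $\delta$-neighbourhood on the circle.

\begin{definition}
Let $0<\delta<1$. A measure $\rho$ is \emph{$\delta$-flat on $E$} if $\rho(\R\setminus E^\delta)\le\delta$ and there is $\ell\in(0,1]$ such that for all $a\in E$ outside a set of $\p$-measure at most $\delta$ the interval $I=[a-\ell,a+\ell]$ satisfies
\[
\rho(I)\ge\frac1\delta,\qquad \int_I\Big|d\rho-\frac{\rho(I)}{2\ell}dx\Big|\le\delta\rho(I).
\]
\end{definition}
We say that a sequence $P_n$ has \emph{no outliers} if $\rho_{P_n}(\R\setminus E^\delta)\to0$ for each $\delta>0$. Suppose in addition that for some $\lambda_n\to\infty$ the measures $\rho_{P_n}/\lambda_n$ converge to $\varrho(x)dx$ in total variation on compact subsets of an open set of full measure in $E$, with $\varrho>0$ almost everywhere. Then the Lebesgue differentiation theorem shows that $\rho_{P_n}$ is $\delta_n$-flat with $\delta_n\to0$.

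\begin{theorem}\label{onepoint}
Let $E$ be an arc.

1. If $P_n$ are integrable, $\rho_{P_n}$ is $\delta_n$-flat on $E$ and $\delta_n\to0$, then \eqref{szego} holds.

2. There is $c=c(s)>0$ with the following property. Let $f\in H_s$ be real, with $\V_E(f)=1$. There is $C=C(s,f,E)$ such that for every integrable $P$ whose intensity is $\delta$-flat on $E$
\[
\sup_x\big|\mathbb P_P(\oS f\le x)-F_{\mathcal N}(x)\big|\le C\delta^{c},
\]
where $F_{\mathcal N}$ is the standard Gaussian distribution function.
\end{theorem}

\begin{remark}
The squares of the particles of the Bessel process of \cite{G1} form an integrable process with density $(2\pi\sqrt x)^{-1}(1+O(x^{-1/2}))$ at infinity. After division by $R^2$ its intensity is $O(R^{-1/4})$-flat on $[0,\infty]$, with $\ell=R^{-1/2}$. So the Kolmogorov--Smirnov distance decays as a power of $R$. The same argument applies to the sine and Airy processes. We have not tried to optimize $c$.
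\end{remark}

Now let $E$ be a union of disjoint segments $E_0,\dots,E_d\subset\R$. For signed measures on $E$ define the energy
\[
\I(\sigma,\sigma')=-2\iint\ln|x-y|\,d\sigma(x)d\sigma'(y),\qquad \I(\sigma)=\I(\sigma,\sigma).
\]
It is positive definite on measures of finite energy and zero total mass. Let $\R_0^{d+1}$ be the space of vectors with zero sum. For $k\in\R_0^{d+1}$ let $\omega_k$ be the measure of least energy with $\omega_k(E_j)=k_j$. It depends linearly on $k$, and its logarithmic potential is continuous and constant on each $E_j$. Put
\[
\mathcal W_E(f)=\sup\Big\{2\int f\,d\sigma-\I(\sigma):\ \sigma(E_0)=\dots=\sigma(E_d)=0\Big\}.
\]
Fix disjoint bounded neighbourhoods $U_j$ of the segments $E_j$.

\begin{theorem}\label{multicut}
Let $P_n$ be integrable and let $\rho_{P_n}$ be $\delta_n$-flat on $E$, $\delta_n\to0$. Assume, passing to a subsequence, that $\rho_{P_n}(U_j)\to\theta_j$ modulo one. Let $Y$ be the random point of the lattice $\{k\in\R_0^{d+1}:k_j+\theta_j\in\Z\}$ with the law
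\begin{equation}\label{discrete}
\mathbb P(Y=k)=\mathrm{const}\cdot\exp\big(-\tfrac12\I(\omega_k)+b\cdot k\big),
\end{equation}
where $b\in\R_0^{d+1}$ is the unique vector for which $\E Y=0$. Then for every real $f\in H_s$
\[
\E_{P_n}e^{\oS f}\to e^{\mathcal W_E(f)/2}\ \E\exp\int f\,d\omega_Y.
\]
\end{theorem}

Local universality, with no rate at all, can replace flatness. This also covers discrete ensembles.

\begin{theorem}\label{local}
In the first part of Theorem \ref{onepoint} and in Theorem \ref{multicut} flatness may be replaced by the following assumption. The sequence has no outliers, and there are $\lambda_n\to\infty$ such that for almost every $a\in E$ and some $a_n=a+O(1/\lambda_n)$ the configuration $\lambda_n(X-a_n)$ converges in law either to a sine process of positive density or to a discrete sine process on $\Z$ of density in $(0,1)$.
\end{theorem}

As an application we remove analyticity and regularity from the several-interval theorem for unitary ensembles.

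\begin{corollary}\label{unitary}
Let $V$ be continuous on $\R$, with $V(x)/\ln|x|\to\infty$ as $|x|\to\infty$. Assume that the support $E$ of its equilibrium measure is a finite union of segments, that this measure has a continuous positive density on an open subset of full Lebesgue measure in $E$, and that the Euler--Lagrange inequality is strict off $E$. Then Theorem \ref{multicut} applies to the ensembles with densities proportional to $\prod_{j<k\le n}(x_j-x_k)^2\prod_{j\le n}e^{-nV(x_j)}$.
\end{corollary}

\section{Structure of the paper}
Below $Q=I-P$, and $\mathcal J_2$ is the Hilbert--Schmidt class. Constants $C,c>0$ may depend on $s$ and $E$, but never on $P$. For $\Im z>0$ put
\[
p_z(x)=\frac{\Im z}{\pi|x-z|^2},\qquad q_P(z)=2\Im z\,\V_P(r_z)^{1/2}.
\]
We will see that $q_P\le1$. The proofs turn on the case of near equality.

\begin{definition}
Let $E$ be a finite union of disjoint arcs. An integrable projection $P$ is \emph{$\eps$-reflectionless on $E$} if

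(a) $\int_E(1-q_P(a+ih))\,d\p(a)\le\eps$ for some $h\in(0,\eps]$;

(b) $\V_P(\chi)\le\eps$ for some Borel $\chi:\R\to[0,1]$ equal to $0$ on $E$ and to $1$ off $E^\eps$.

\noindent A sequence $P_n$ is \emph{asymptotically reflectionless} if this holds with $\eps=\eps_n\to0$.
\end{definition}

The Central Limit Theorem is obtained in three steps.

\textbf{Step 1.} The hypotheses of our theorems imply this property.
\begin{lemma}\label{flatlemma}
If $\rho_P$ is $\delta$-flat on $E$, then $P$ is $C\delta^{1/4}$-reflectionless on $E$. Under the assumption of Theorem \ref{local} the sequence $P_n$ is asymptotically reflectionless on $E$.
\end{lemma}

\textbf{Step 2.} The property is stable. For real $f\in H_s$ let $P^f$ be the orthogonal projection onto $e^{f/2}\ran P$.
\begin{lemma}\label{tilt}
The projection $P^f$ is integrable, and
\begin{equation}\label{laplace}
\ln\E_Pe^{\oS f}=\int_0^1(1-t)\V_{P^{tf}}(f)\,dt.
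\end{equation}
If $P$ is $\eps$-reflectionless on $E$ with $\eps\le1$, then $P^f$ is $e^{C\|f\|_{H_s}}\sqrt\eps$-reflectionless on $E$.
\end{lemma}

\textbf{Step 3.} On an arc the property determines the variance.
\begin{lemma}\label{comparison}
Let $E$ be an arc. For each $g\in C^\infty(\T)$ there are numbers $s_j^E(g)\ge0$ with $\sum s_j^E(g)^2=2\V_E(g)$ such that the following holds. If $P$ is $\eps$-reflectionless on $E$ and $\eps\le\eps_0(E)$, then the singular values $s_j$ of $[P,g]$ satisfy
\[
\sum_j|s_j^2-s_j^E(g)^2|\le C\eps^{1/8}\|g\|_{C^7(\T)}^2.
\]
In particular, the same bound holds for $|\V_P(g)-\V_E(g)|$.
\end{lemma}

\begin{corollary}\label{core}
If $P_n$ is asymptotically reflectionless on an arc $E$, then \eqref{szego} holds.
\end{corollary}
\begin{proof}
For smooth $f$ the last two lemmata give $\V_{P_n^{tf}}(f)\to\V_E(f)$ uniformly in $t\in[0,1]$, and we apply \eqref{laplace}. Proposition \ref{universal} and Fatou's lemma show that $\V_E(f)\le C\|f\|_{H_s}^2$ on $H_s$. So \eqref{szego} extends to $H_s$ by continuity.
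\end{proof}

In Section 4 we construct the Weyl matrix and prove the variance bound. Sections 5, 6 and 7 contain the proofs of the three lemmata. Theorems \ref{classification} and \ref{onepoint} are proved in Section 8, and the remaining results in Section 9.

\section{The Weyl matrix and the variance bound}
The superscript $t$ denotes transposition. Since $K$ is real, $PfQ=(QfP)^t$. Hence for bounded $f$
\begin{equation}\label{HSvar}
\V_P(f)=\tfrac12\HS{[P,f]}^2=\HS{QfP}^2,\qquad \HS{PfP}^2+\V_P(f)=\int|f|^2d\rho_P.
\end{equation}
Put $v=(A,B)^t$ and $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Define $\Gamma_z:\C^2\to L_2(\mu)$ by $\Gamma_zu=r_zv^tu$. Then \eqref{integrable} reads
\begin{equation}\label{comm}
[P,r_z]=\Gamma_zJ\Gamma_z^t.
\end{equation}
If $A$ and $B$ are linearly dependent, then $\V_P$ and $q_P$ vanish identically. In this section we assume that they are independent. For symmetric $2\times2$ matrices put $\langle X,X'\rangle=\tr(XJX'J^t)$, so that $\langle X,X\rangle=2\det X$.

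\begin{lemma}\label{weyl}
There are symmetric matrices $M(z)$, $z\notin\R$, with $M(\bar z)=\overline{M(z)}$ and
\begin{equation}\label{Mprop}
(P-Q)\Gamma_z=\Gamma_zJM(z),\quad \det M(z)=-1,\quad M(z)-M(w)=2\int(r_z-r_w)vv^td\mu.
\end{equation}
In the upper half-plane $q_P=\sqrt{\det\Im M}$. This function is superharmonic and at most $1$, and for real $u\ne0$
\begin{equation}\label{arg}
|\arg u^tM(z)u-\pi/2|\le2\sqrt{1-q_P(z)}.
\end{equation}
\end{lemma}
\begin{proof}
The involution $P-Q$ anticommutes with $[P,r_z]$, whose range is $\ran\Gamma_z$. Therefore $(P-Q)\Gamma_z=\Gamma_zN(z)$, where $N^2=I$ and $NJ+JN^t=0$. The last relation means that $\tr N=0$. So $\det N=-1$, and $M=J^{-1}N$ is symmetric. Apply $P-Q$ to the identity $\Gamma_z-\Gamma_w=(z-w)r_z\Gamma_w$. By \eqref{comm},
\[
\Gamma_zN(z)-\Gamma_wN(w)=(\Gamma_z-\Gamma_w)N(w)+2(z-w)\Gamma_zJ\Gamma_z^t\Gamma_w.
\]
This proves \eqref{Mprop}. From \eqref{integrable} we also get
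\begin{equation}\label{cov}
\V_P(r_z,r_w)=\det\int r_zr_wvv^td\mu=\frac{\det(M(z)-M(w))}{4(z-w)^2}=-\frac{2+\langle M(z),M(w)\rangle}{4(z-w)^2}.
\end{equation}
Taking $w=\bar z$ gives the formula for $q_P$. Thus $q_P$ is the minimum over $T\in SL_2(\R)$ of the harmonic functions $\frac12\tr(T\Im M\,T^t)$, and it is superharmonic.

Replacing $v$ by $Tv$ preserves $K$ and replaces $M$ by $TMT^t$. At a given $z$ we may therefore make $\Im M(z)$ scalar and $\Re M(z)$ diagonal. Since $\det M=-1$, after exchanging the entries if necessary,
\begin{equation}\label{normal}
M(z)=\diag(e^{i\phi},-e^{-i\phi}),\qquad 0<\phi\le\pi/2,\qquad q_P(z)=\sin\phi.
\end{equation}
Hence $q_P\le1$ and $\arg u^tM(z)u\in[\phi,\pi-\phi]$, which gives \eqref{arg}.
\end{proof}

From now on $M$ is normalized by \eqref{normal} at $z=i$. Put $d\Sigma=2(1+x^2)^{-1}vv^td\mu$. This is a positive matrix measure on the circle, of total mass $q_P(i)I$. We have
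\begin{equation}\label{herglotz}
M(z)=\Re M(i)+\int k(x,z)\,d\Sigma(x),\qquad k(x,z)=\frac{1+xz}{x-z}=i\,\frac{\zeta(x)+\zeta(z)}{\zeta(x)-\zeta(z)}.
\end{equation}
Note that $|k(x,z)|\le2/\dd(z)$, where $\dd(z)=1-|\zeta(z)|$. Further, \eqref{integrable} gives
\[
|\zeta(x)-\zeta(y)|^2K(x,y)^2d\mu(x)d\mu(y)=\langle d\Sigma(x),d\Sigma(y)\rangle,
\]
and therefore
\begin{equation}\label{varSigma}
\V_P(f)=\frac12\iint|\Delta f|^2\langle d\Sigma(x),d\Sigma(y)\rangle,\qquad \Delta f(x,y)=\frac{f(x)-f(y)}{\zeta(x)-\zeta(y)}.
\end{equation}
For an arc $E$ the matrix $M_E=\diag(m_E,-1/m_E)$ has the representation \eqref{herglotz} with the measure $d\Sigma_E=\diag(|m_E|,|m_E|^{-1})\,d\p$ on $E$. For this measure the integral \eqref{varSigma} equals $\V_E(f)$.

\begin{proof}[Proof of the first bound of Proposition \ref{universal}]
The function $U_z(x)=(x-z)/(x-\bar z)$ satisfies $\V_P(U_z)=q_P(z)^2\le1$. With $\xi=\zeta(x)$, $\xi'=\zeta(y)$ and $w=\zeta(z)$ we have
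\[
|U_z(x)-U_z(y)|=\frac{(1-|w|^2)|\xi-\xi'|}{|\xi-w||\xi'-w|}.
\]
Divide $\T$ into $L\ge2$ equal arcs $I_k$, and let $w$ be the midpoint of $I_k$ multiplied by $1-1/L$. For $\xi\in I_k$ the last expression is at least $c\min(1,L|\xi-\xi'|)$. Hence
\[
\int_{I_k}\int\min(1,L|\xi-\xi'|)^2K^2d\mu\,d\mu\le C.
\]
Let $f$ be a trigonometric polynomial of degree at most $L$. Let $a_k$ be the supremum of $|f|+|f'|/L$ over $I_k$ and its two neighbours. For $\xi\in I_k$ and $\xi'\in I_l$ we have $|f(\xi)-f(\xi')|\le C(a_k+a_l)\min(1,L|\xi-\xi'|)$. The Sobolev and Bernstein inequalities now give
\[
\V_P(f)\le C\sum a_k^2\le CL\|f\|_{L_2(\T)}^2.
\]
For $f\in H_s$ split the uniformly convergent Fourier series into dyadic blocks $f_j$. Then $\V_P(f)^{1/2}\le C\sum2^{j/2}\|f_j\|_{L_2(\T)}\le C\|f\|_{H_s}$.
\end{proof}
The second bound follows from the first one and \eqref{laplace}.

\section{Proof of Lemma \ref{flatlemma}}
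The following inequality connects the intensity with the variance.

\begin{lemma}\label{KP}
Let $\Im z>0$ and let $F_j\in L_2(\mu)$ satisfy $\sum_j|F_j|^2d\mu\le p_z\,dx$. Then $\sum_j\|PF_j\|^2\le q_P(z)$.
\end{lemma}
\begin{proof}
Put $U=U_z$ and $q=q_P(z)$. The self-adjoint operator $W=P-U^*PU=U^*[U,P]$ has rank at most two. Moreover,
\[
\HS W^2=2q^2,\qquad \tr W=\HS{QUP}^2-\HS{PUQ}^2=0.
\]
So its nonzero eigenvalues are $\pm q$, and $(WF,F)\le q|(F,e)|^2$ for some unit vector $e$. Summing over the vectors $U^lF_j$ we get
\begin{equation}\label{telescope}
\|PF_j\|^2-\|PU^nF_j\|^2\le q\sum_{l\ge0}|(U^lF_j,e)|^2.
\end{equation}
Let $w$ be the density of the absolutely continuous part of $\mu$. The functions $F_j$ vanish almost everywhere for the singular part, and the functions $U^l$ are orthonormal in $L_2(p_zdx)$. By Bessel's inequality,
\[
\sum_j\sum_l|(U^lF_j,e)|^2\le\sum_j\int\frac{|F_j|^2|e|^2w^2}{p_z}\,dx\le\int|e|^2w\,dx\le1.
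\]
This holds for any unit vector $e$, so $U^nF_j\to0$ weakly. The operator $P\chi_{[-R,R]}$ is compact for each $R$, and $|U^nF_j|=|F_j|$. Therefore $PU^nF_j\to0$. It remains to let $n\to\infty$ in \eqref{telescope} and sum over $j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flatlemma}]
In both statements condition (b) follows from \eqref{HSvar}, with $\chi$ the indicator of $\R\setminus E^\delta$. We check condition (a).

\textbf{1. Flat intensity.} Let $I=[a-\ell,a+\ell]$ be an interval satisfying the two inequalities in the definition of flatness for $\rho=\rho_P$. Put
\[
\lambda=\frac{\rho(I)}{2\ell},\qquad h=\ell\sqrt\delta,\qquad z=a+ih,\qquad g=\lambda^{-1/2}\big(\sqrt{p_z}-\sqrt{p_z(a+\ell)}\big)_+.
\]
The function $g$ is supported in $I$. It is a Lipschitz function of $r_z$ with constant $(h/\pi\lambda)^{1/2}$. Using $q_P\le1$ and $p_z\le1/(\pi h)$, we obtain
\begin{gather*}
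\V_P(g)\le\frac1{4\pi\lambda h}\le\sqrt\delta,\qquad \int g^2|d\rho-\lambda dx|\le\frac{2\ell\delta}{\pi h}\le\sqrt\delta,\\
\int(\sqrt\lambda g-\sqrt{p_z})^2dx\le\frac{4h}{\pi\ell}\le2\sqrt\delta.
\end{gather*}
By \eqref{HSvar} these bounds give $\HS{PgP}\ge1-C\delta^{1/4}$.

Let $\rho'$ be the density of the absolutely continuous part of $\rho$. Put $\tilde g=g\sqrt{\lambda/\rho'}$, except that $\tilde g=0$ where $\rho'=0$ and on a Lebesgue null set carrying the singular part of $\mu$. Then $\tilde g^2d\rho\le p_zdx$, and
\[
\HS{(g-\tilde g)P}^2=\int(g-\tilde g)^2d\rho\le\int g^2|d\rho-\lambda dx|\le\sqrt\delta.
\]
Apply Lemma \ref{KP} to $F_j=\tilde ge_j$, where $e_j$ is an orthonormal basis of $\ran P$. We get
\[
q_P(a+ih)\ge\HS{P\tilde gP}^2\ge1-C\delta^{1/4}.
\]
Integration in $a$ gives (a).

\textbf{2. Local convergence.} Off the diagonal, the measure $K^2d\mu\,d\mu$ is the difference of $\rho_P\otimes\rho_P$ and the second correlation measure. The number of particles in a bounded set is a sum of independent Bernoulli variables, so tightness bounds all its moments. Convergence in law therefore implies vague convergence of the correlation measures, and $q(z)$ is lower semicontinuous under it. The functions $q_P$ are locally equicontinuous by Proposition \ref{universal}, so the point $z$ may vary in a compact set.

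For a sine process of density $\varrho$ we have $v=\pi^{-1/2}(\sin\pi\varrho x,\cos\pi\varrho x)^t$, and
\begin{equation}\label{qsine}
q(z)^2=\Big(\int p_z\,d\mu\Big)^2-\Big|\int e^{2\pi i\varrho x}p_z\,d\mu\Big|^2.
\end{equation}
Here $\mu$ is Lebesgue measure, or counting measure on $\Z$ and $0<\varrho<1$. In both cases $q(z)\to1$ as $\Im z\to\infty$, uniformly in $\Re z$; in the second case use Poisson summation. The definition of $q$ is invariant under affine changes of variable. Hence for almost every $a\in E$
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\big(1-q_{P_n}(a+iL/\lambda_n)\big)=0.
\]
By Fatou's lemma and dominated convergence, (a) holds for any given $\eps$ and all large $n$, with $h=L/\lambda_n$ and $L=L(\eps)$.
\end{proof}

\begin{remark}
Weak convergence of the intensity is not sufficient in Theorem \ref{onepoint}. By the sampling theorem, the sine kernel of density one is also a projection kernel for $d\mu=(1+\cos2\pi x)dx$. Under dilations its normalized intensity tends weakly to Lebesgue measure. By \eqref{qsine}, $q^2$ tends to the constant $3/4$. This is not the case for any $\V_E$, so by Theorem \ref{classification} no subsequential limit is Gaussian.
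\end{remark}

\section{Proof of Lemma \ref{tilt}}
Put $G=e^{f/2}$ and $T=I+P(G^2-1)P$. Then $P^f=GPT^{-1}PG$, so $P^f$ is real and locally trace class. Let $Q^f=I-P^f$. We have $Q^fGP=0$ and $QG^{-1}P^f=0$. Therefore, for bounded $g$,
\begin{equation}\label{corner}
Q^fgP^f=Q^fG\,(QgP)\,G^{-1}P^f,\qquad \V_{P^f}(g)\le e^{2\|f\|_\infty}\V_P(g).
\end{equation}
The rank of $[P,r_i]$ is twice that of $Qr_iP$. So \eqref{corner} shows that $[P^f,r_i]$ has rank at most two. If $K^f$ is the kernel of $P^f$, it follows that $(x-y)K^f(x,y)|r_i(x)r_i(y)|$ is a real antisymmetric square integrable kernel of rank at most two. This is \eqref{integrable}.

Let $g\in H_s$ be real, $P_t=P^{f+tg}$ and $Q_t=I-P_t$. Differentiating the formula for $P_t$, we find
\begin{equation}\label{flow}
\dot P_t=\tfrac12(Q_tgP_t+P_tgQ_t),\qquad \HS{\dot P_t}^2=\tfrac12\V_{P_t}(g).
\end{equation}
The variance bound gives
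\begin{equation}\label{HSdiff}
\HS{P^{f+g}-P^f}\le C\|g\|_{H_s}.
\end{equation}
Suppose that $f$ and $g$ have compact support, or that $P$ has finite rank. Then $\E_Pe^{S_f}=\det T$. Differentiating the determinant, and then using \eqref{flow}, we get
\begin{equation}\label{derivs}
\frac d{dt}\ln\E_Pe^{S_{f+tg}}=\int g\,d\rho_{P_t},\qquad \frac{d^2}{dt^2}\ln\E_Pe^{S_{f+tg}}=\V_{P_t}(g).
\end{equation}
This proves \eqref{laplace}, and with it the second bound of Proposition \ref{universal}, for $f\in\R+C_c^\infty(\R)$. That bound extends to $H_s$ by Fatou's lemma, and it makes the left-hand side of \eqref{laplace} continuous on $H_s$. The right-hand side is continuous by \eqref{HSdiff}. So \eqref{laplace} holds in general.

Finally, let $P$ be $\eps$-reflectionless. Condition (b) for $P^f$ follows from \eqref{corner}. By \eqref{HSvar}, for $z=a+ih$,
\[
|q_{P^f}(z)-q_P(z)|\le2\sqrt2\,h\,\HS{r_z(P^f-P)}.
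\]
Since $\int|r_{a+ih}(x)|^2da=\pi/h$ for every $x$, we obtain
\[
\int|q_{P^f}(a+ih)-q_P(a+ih)|^2da\le8\pi h\HS{P^f-P}^2\le C\eps\|f\|_{H_s}^2.
\]
Condition (a) for $P^f$ follows, with the same $h$. \qed

\section{Proof of Lemma \ref{comparison}}
We use two standard facts about a Herglotz function $m$, that is, a holomorphic self-map of the upper half-plane. The first is the exponential representation
\begin{equation}\label{exprep}
\ln m(z)=\ln|m(i)|+\int k(a,z)\arg m(a+i0)\,d\p(a).
\end{equation}
The second is Kolmogorov's inequality
\begin{equation}\label{kolm}
\int|m(a+ih)|^{1/2}d\p(a)\le\sqrt2\,|m(i+ih)|^{1/2}.
\end{equation}
It holds because the harmonic function $\Re\sqrt{-im}$ is at least $|m|^{1/2}/\sqrt2$.

Let $E$ be a finite union of disjoint arcs. Denote by $\mathcal R_E$ the class of Herglotz functions whose boundary argument equals $\pi/2$ on $E$ and, in each complementary arc, equals $\pi$ on an initial part and $0$ on the rest. Either part may be empty.

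\begin{lemma}\label{stability}
Let $P$ be $\eps$-reflectionless on $E$, with $\eps\le\eps_0(E)$. Then $q_P(i)\ge c$. For each real unit vector $u$ there is $m_0\in\mathcal R_E$ with $|m_0(i)|\le C$ and
\[
|u^tM(z)u-m_0(z)|\le C\eps^{1/4}\dd(z)^{-2},\qquad\Im z>0.
\]
\end{lemma}
\begin{proof}
By superharmonicity and condition (a),
\[
q_P(i)\ge\int q_P(a+ih)p_{i-ih}(a)\,da\ge\tfrac12(\p(E)-\eps)\ge c.
\]
So $m=u^tMu$ is a Herglotz function with $c\le|m(i+ih)|\le C$. By \eqref{arg},
\begin{equation}\label{argE}
\int_E|\arg m(a+ih)-\pi/2|\,d\p(a)\le2\sqrt\eps.
\end{equation}

\textbf{1. The mass of $\Sigma$ off $E^\eps$.} Fix a segment $I_0\subset\R$ in the interior of $E$. By \eqref{argE}, and by \eqref{kolm} for $-1/m$, we have $\Im m(a+ih)\ge c$ on at least half of $I_0$. With \eqref{herglotz} this gives
\[
c\le\int_{I_0}\Im m(a+ih)\,da\le Cu^t\Sigma(E)u+Ch.
\]
As $u$ is arbitrary, $\Sigma(E)\ge cI$. Put $F=\R\setminus E^\eps$. Condition (b) and \eqref{varSigma} yield
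\[
\eps\ge\V_P(\chi)\ge\tfrac14\langle\Sigma(E),\Sigma(F)\rangle\ge c\tr\Sigma(F).
\]

\textbf{2. The argument off $E$.} Write $m=m_1+m_2$, where $m_2=\int_Fk(x,\cdot)\,u^td\Sigma(x)u$. Then $|m_2(i+ih)|\le C\eps$ and $|\arg m-\arg m_1|\le\pi\min(1,|m_2/m|)$. The Cauchy--Schwarz inequality and \eqref{kolm}, applied to $m_2$ and $-1/m$, give
\[
\int|\arg m-\arg m_1|(a+ih)\,d\p(a)\le\pi\int|m_2/m|^{1/4}(a+ih)\,d\p(a)\le C\eps^{1/4}.
\]
On each arc complementary to the closure of $E^\eps$ the function $m_1$ is real, analytic and increasing. Its argument there is first $\pi$ and then $0$. Let $\xi_0$ be the boundary argument of a function from $\mathcal R_E$, chosen to coincide with $\arg m_1$ on these arcs.

Suppose that $a\in F$ lies at distance at least $\sqrt\eps$ from the endpoints of these arcs and from the zeros of $m_1$ in them. The Poisson formula then gives $|\arg m_1(a+ih)-\xi_0(a)|\le Ch/\sqrt\eps\le C\sqrt\eps$. The remaining points of $\R\setminus E$ have $\p$-measure $O(\sqrt\eps)$. Together with \eqref{argE} we obtain
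\[
\int_\R|\arg m(a+ih)-\xi_0(a)|\,d\p(a)\le C\eps^{1/4}.
\]

\textbf{3. Conclusion.} Let $m_0$ have the argument $\xi_0$ and satisfy $|m_0(i)|=|m(i+ih)|$. By \eqref{exprep}, $|\ln m(z+ih)-\ln m_0(z)|\le C\eps^{1/4}/\dd(z)$. Both $m(\cdot+ih)$ and $m_0$ are Herglotz functions bounded at $i$, so both are $O(1/\dd(z))$. Their difference is therefore $O(\eps^{1/4}\dd(z)^{-2})$. Finally, $|m(z+ih)-m(z)|\le Ch\,\dd(z)^{-2}$ by \eqref{herglotz}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{comparison}]
Put $\eta=\eps^{1/4}$. We first show that
\begin{equation}\label{Mclose}
M(z)=M_E(z)+O(\eta\,\dd(z)^{-2}).
\end{equation}
If $E=\T$, then $\mathcal R_E$ consists of imaginary constants, and \eqref{Mclose} follows from Lemma \ref{stability} and \eqref{normal}.

Otherwise $m_E$ is imaginary on $E$ and increases from $0$ to $\infty$ along the complementary arc. Hence $\mathcal R_E$ consists of the nonzero functions $\alpha m_E-\beta/m_E$ with $\alpha,\beta\ge0$. By polarization,
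\[
M=m_EC_1-m_E^{-1}C_2+O(\eta\,\dd^{-2})
\]
with bounded real symmetric matrices $C_1,C_2$. Evaluating the identity $\det M=-1$ at three fixed points gives $\det C_1=O(\eta)$. Write $m_E(i)=e^{i\psi}$, $0<\psi<\pi/2$. Comparison with \eqref{normal} shows that, up to $O(\eta)$,
\[
C_1=\frac{\diag(\sin(\phi+\psi),\sin(\phi-\psi))}{\sin2\psi},\qquad C_2=\frac{\diag(\sin(\phi-\psi),\sin(\phi+\psi))}{\sin2\psi}.
\]
As $\sin(\phi+\psi)\ge c$, we get $\phi=\psi+O(\eta)$. This proves \eqref{Mclose}.

Now use \eqref{herglotz} and the Cauchy estimate on the circle $|\zeta|=1-1/(1+|n|)$. They give
\begin{equation}\label{fourier}
\Big\|\int\zeta^n\,d(\Sigma-\Sigma_E)\Big\|\le C\eta(1+|n|)^2,\qquad n\in\Z.
\end{equation}

Put $w=\sqrt2\,v/|x+i|$, so that $ww^td\mu=d\Sigma$. Up to unimodular factors in $x$ and in $y$, the kernel of $[P,g]$ is $\Delta g(x,y)\,w(x)^tJw(y)$. Expand $\Delta g=\sum c_{kl}\zeta(x)^k\zeta(y)^{-l}$ and put $b_k=(1+|k|)^3$. The operator with this kernel equals $\mathcal T\mathcal C\mathcal T^*$, where
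\[
\mathcal T:\ell_2(\Z;\C^2)\to L_2(\mu),\quad \mathcal Tu=\sum_kb_k^{-1}\zeta^kw^tu_k,\qquad \mathcal C=(b_kc_{kl}b_lJ)_{k,l}.
\]
We have $\HS{\mathcal C}\le C\|\Delta g\|_{C^6}\le C\|g\|_{C^7}$. The Gram operator $\mathcal G=\mathcal T^*\mathcal T$ has the blocks $(b_kb_l)^{-1}\int\zeta^{l-k}d\Sigma$, and $s_j$ are the singular values of $\mathcal G^{1/2}\mathcal C\mathcal G^{1/2}$.

Define $\mathcal G_E\ge0$ and $s_j^E(g)$ in the same way, with $\Sigma_E$ in place of $\Sigma$. Then
\[
\sum_j s_j^E(g)^2=\tr(\mathcal G_E\mathcal C\mathcal G_E\mathcal C^*)=\iint|\Delta g|^2\langle d\Sigma_E,d\Sigma_E\rangle=2\V_E(g).
\]
Both Gram operators have norm at most $C$. By \eqref{fourier} we have $\|\mathcal G-\mathcal G_E\|\le C\eta$, whence $\|\mathcal G^{1/2}-\mathcal G_E^{1/2}\|\le C\sqrt\eta$. The $\ell_2$-distance between the singular values of two operators is at most their Hilbert--Schmidt distance. So $\|(s_j-s_j^E(g))_j\|_{\ell_2}\le C\sqrt\eta\,\|g\|_{C^7}$, and the lemma follows from the Cauchy--Schwarz inequality.
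\end{proof}

\section{Proof of Theorems \ref{classification} and \ref{onepoint}}
We first express the third and fourth cumulants through $M$. Denote by $\kappa_j(f_1,\dots,f_j)$ the joint cumulant of $\oS{f_1},\dots,\oS{f_j}$.

\begin{lemma}
For distinct nonreal $z_1,z_2,z_3$ and $N_j=JM(z_j)$ we have
\begin{equation}\label{k3}
\kappa_3(r_{z_1},r_{z_2},r_{z_3})=\frac{\tr(N_1N_2N_3)}{4(z_1-z_2)(z_2-z_3)(z_3-z_1)}.
\end{equation}
For $h=\Im z>0$, $f=2hr_z$, $X=\Im M(z)$ and $Z=hM'(z)$ we have
\begin{equation}\label{k4}
\kappa_4(f,f,\bar f,\bar f)=\langle X,X\rangle-\langle Z,\bar Z\rangle-2\tr(JZJXJ\bar ZJX)-\tr\big((JX)^4\big).
\end{equation}
\end{lemma}
\begin{proof}
Let first $f\in C_c^\infty(\R)$ be real. For a cyclic word in $P$ and $Q$ write $[PX_2\dots X_j]=\tr(PfX_2f\cdots X_jfP)$. By \eqref{flow}, the operator $\tilde P=e^{-tf/2}P^{tf}e^{tf/2}$ has the derivative $\tilde Pf(I-\tilde P)$, and conjugation by $e^{tf/2}$ does not change the value of a word. So differentiation in $t$ acts on words by the Leibniz rule, with $P\mapsto PQ$ and $Q\mapsto-PQ$. Starting from $\kappa_2=[PQ]$, we get from \eqref{derivs}
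\[
\kappa_3=[PQQ]-[PPQ],\qquad \kappa_4=[PQQQ]+[PPPQ]-2[PPQQ]-2[PQPQ].
\]
Let $D_f=PfQ-QfP$ be the commutator of $P$ and $f$. Then $\tr D_f^4=2[PQPQ]$ and
\[
\tr(D_ffD_ff-D_f^2f^2)=[PQQQ]+[PPPQ]-2[PPQQ]+4[PQPQ].
\]
Consequently
\[
\kappa_3=\tr\big((P-Q)D_f^2f\big),\qquad \kappa_4=\frac12\iint(f(x)-f(y))^4K^2d\mu\,d\mu-3\tr D_f^4.
\]
By Proposition \ref{universal}, the polarizations of these identities extend to complex functions from $H_s$.

By \eqref{comm} and \eqref{Mprop},
\[
\tr\big((P-Q)D_{r_{z_1}}D_{r_{z_2}}r_{z_3}\big)=\tfrac14\tr\big(N_1\,N[z_1,z_2]\,N[z_1,z_2,z_3]\big),
\]
where the last two factors are divided differences of $N=JM$. The trace of a product of three traceless $2\times2$ matrices is an alternating form. So this expression equals the right-hand side of \eqref{k3}. It is already symmetric in $z_1,z_2,z_3$, and \eqref{k3} follows.

Now take $f=2hr_z=-i(\bar U_z-1)$. Polarization gives
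\[
\kappa_4(f,f,\bar f,\bar f)=\frac12\iint|f(x)-f(y)|^4K^2d\mu\,d\mu-2\tr(D_f^2D_{\bar f}^2)-\tr\big((D_fD_{\bar f})^2\big).
\]
The measure $d\Sigma_z=2h|r_z|^2vv^td\mu$ satisfies $\int d\Sigma_z=X$ and $\int\bar U_zd\Sigma_z=Z$. Moreover,
\[
|f(x)-f(y)|^2K^2d\mu\,d\mu=\langle d\Sigma_z,d\Sigma_z\rangle,\qquad \tfrac12|f(x)-f(y)|^2=1-\Re\big(\bar U_z(x)U_z(y)\big).
\]
This gives the first two terms of \eqref{k4}. The other two follow from \eqref{comm}, because $2h\Gamma_z^t\Gamma_z=Z$ and $2h\Gamma_z^t\Gamma_{\bar z}=X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
Condition 1 implies condition 2 by Proposition \ref{universal}, and \eqref{szego} implies condition 1.

\textbf{Condition 3 implies \eqref{szego}.} By continuity $\V_{P_n}\to\V_E$ on $H_s$. Hence $q_{P_n}(z)\to\sqrt{\det\Im M_E(z)}=\sin\arg m_E(z)$. The limit tends to $1$ as $z$ approaches an interior point of $E$. This gives (a) for any fixed $\eps$ and all large $n$. For (b) take a smooth $\chi$ and note that $\V_E(\chi)=0$. Now apply Corollary \ref{core}.

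\textbf{Condition 2 implies condition 3.} Since $\V_\infty\not\equiv0$, formula \eqref{varSigma} shows that $\liminf q_{P_n}(i)>0$. Along a subsequence the normalized measures $\Sigma_n$ converge weakly on $\T$, and $M_n\to M$ locally uniformly. Here $\det M=-1$, and $\Im M(i)$ is a positive multiple of $I$.

By polarization and continuity, all third and fourth joint cumulants of functions from $H_s$ tend to zero. So the right-hand sides of \eqref{k3} and \eqref{k4} vanish for $M$. Both expressions are invariant under $M\mapsto TMT^t$, $T\in SL_2(\R)$.

The form $\tr(N_1N_2N_3)$ is a volume form on the three-dimensional space of traceless matrices. Therefore the matrices $M(z)$, $z\notin\R$, span a space of dimension at most two. This space is closed under complex conjugation and contains $I$. So it is spanned by $I$ and one real symmetric matrix. After a rotation, $M=\diag(m,-1/m)$ with a Herglotz function $m$.

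Fix $z$ with $h=\Im z>0$. Multiplying $m$ by a positive number, assume that $m(z)=e^{i\phi}$. Then $X=I\sin\phi$ and $Z=hm'(z)\diag(1,e^{-2i\phi})$. The right-hand side of \eqref{k4} equals
\[
2\sin^2\phi-2h^2|m'|^2\cos2\phi-4h^2|m'|^2\sin^2\phi-2\sin^4\phi=2\sin^2\phi\cos^2\phi-2h^2|m'|^2.
\]
Its vanishing means that
\[
\Im z\cdot|(m^2)'(z)|=|\Im m^2(z)|.
\]
This identity is unaffected by the multiplication we made, so it holds at every $z$.

If $\Im m^2\equiv0$, then $m$ is an imaginary constant. Otherwise one of the functions $\pm m^2$ is, on some disc, a holomorphic local isometry of the hyperbolic metric of the upper half-plane. It is then a M\"obius automorphism. Exchanging the two diagonal entries if necessary and rescaling, in all cases we get $M=M_E$ for an arc $E$. Passing to the limit in \eqref{varSigma} gives $\V_\infty=\V_E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onepoint}]
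The first part follows from Lemma \ref{flatlemma} and Corollary \ref{core}. For the second it suffices to prove the bound $C\eps^c$ for $\eps$-reflectionless $P$ and small $\eps$. We may assume that an asymptotically reflectionless sequence exists, since otherwise there is nothing to prove. Constants may now depend on $f$.

Put $L=\eps^{-1/1000}$. Let $f_L$ be the Fourier sum of $f$ of degree $\lfloor L\rfloor$, multiplied by a positive constant so that $\V_E(f_L)=1$. Then
\[
\|f_L\|_{H_s}\le C,\qquad\|f_L\|_{C^7}\le CL^7,\qquad\|e^{iuf_L}\|_{C^7}\le CL^{14}\quad\text{for }|u|\le L.
\]
Proposition \ref{universal} with an exponent $s'\in(1/2,s)$ gives $\V_P(f-f_L)\le CL^{2(s'-s)}$. By Chebyshev's inequality, replacing $f$ by $f_L$ changes the distance to the Gaussian law by at most $C\V_P(f-f_L)^{1/3}$. So it suffices to treat $f_L$. Put $\varphi(u)=\E_P\exp(iu\oS{f_L})$, and define $T>0$ by $e^{T^2}=\eps^{-1/100}$.

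\textbf{1. Low frequencies.} Let $t$ be real, $|t|\le T$. By Lemma \ref{tilt}, $P^{tf_L}$ is $\eps^{2/5}$-reflectionless for small $\eps$. Lemma \ref{comparison} and \eqref{laplace} give
\[
\big|\ln\E_P\exp(t\oS{f_L})-t^2/2\big|\le CT^2\eps^{1/20}L^{14}\le\eps^{3/100}.
\]
The entire function $\E_P\exp(t\oS{f_L})-e^{t^2/2}$ is therefore bounded by $3e^{T^2/2}$ in the disc $|t|\le T$, and by $3e^{T^2/2}\eps^{3/100}$ on its real diameter. In either half-disc, the harmonic measure of the diameter at a point $iu$ with $|u|\le T/2$ is at least $1-\frac4\pi\arctan\frac12>\frac13$. By the two constants theorem,
\[
|\varphi(u)-e^{-u^2/2}|\le3\eps^{1/200},\qquad|u|\le T/2.
\]

\textbf{2. High frequencies.} Put $g=e^{iuf_L}$ and $H=QgP$. Then
\[
|\varphi(u)|^2=\det(Q+P\bar gPgP)=\det(I-H^*H).
\]
For a compactly supported function in place of $f_L$ this is the product of two Fredholm determinants, and the general case follows by approximation in $H_1$. The commutator $[P,g]=H^t-H$ has the singular values of $H$, each taken twice. Hence $|\varphi(u)|^4=\prod(1-s_j^2)$, with $s_j\le1$.

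Apply this identity, with $g$ fixed, along an asymptotically reflectionless sequence. Lemma \ref{comparison} and Corollary \ref{core} show that $s_j^E(g)\le1$ and $\prod(1-s_j^E(g)^2)=e^{-2u^2}$. Two products of numbers from $[0,1]$ differ by at most the sum of the absolute differences of their factors. So for our $P$
\[
|\varphi(u)|^4\le e^{-2u^2}+C\eps^{1/8}L^{28}\le C\eps^{1/200},\qquad T/2\le|u|\le L.
\]

Since $\oS{f_L}$ is centred and has bounded variance, the two estimates give
\[
|\varphi(u)-e^{-u^2/2}|\le C\min(u^2,\eps^{1/800}),\qquad|u|\le L.
\]
By the smoothing inequality \cite[Section XVI.3]{Fe}, the Kolmogorov--Smirnov distance is at most
\[
\frac1\pi\int_{-L}^L|\varphi(u)-e^{-u^2/2}|\frac{du}{|u|}+\frac CL\le C\eps^{1/1000}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{multicut} and \ref{local}}
In the proof of Theorem \ref{multicut} we use only that $P_n$ is asymptotically reflectionless on $E$ and has no outliers. Theorem \ref{local} then follows from Lemma \ref{flatlemma} and Corollary \ref{core}. Note that $P_n$ has finite rank for large $n$, so \eqref{derivs} applies.

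Let $\mathcal M$ be the set of all locally uniform limits of the normalized matrices $M_n$ of asymptotically reflectionless sequences. Let $\Pi$ be the monic polynomial with simple zeros at the $2d+2$ endpoints of $E$. By \eqref{exprep}, a function from $\mathcal R_E$ is a real polynomial of degree at most $d+1$ divided by $\sqrt\Pi$. So, by Lemma \ref{stability}, every $M\in\mathcal M$ has the form
\begin{equation}\label{finitegap}
M(z)=\mathcal P(z)/\sqrt{\Pi(z)},
\end{equation}
where $\mathcal P$ is a real matrix polynomial of degree at most $d+1$, with coefficients bounded uniformly in $M$. The corresponding measure $\Sigma$ is supported on $E$. Denote by $\V_M$ the form \eqref{varSigma} for this measure. It is the limit of the forms $\V_{P_n}$ on smooth functions, and it satisfies \eqref{cov}.

Let $\mathcal A$ be the space of real functions from $C^\infty(\T)$ which are analytic near $E$. Choose $\chi_j\in\mathcal A$ supported in $U_j$ and equal to one near $E_j$. For $\gamma\in\R^{d+1}$ put $\chi_\gamma=\sum\gamma_j\chi_j$. For continuous $f$ define $\gamma(f)\in\R_0^{d+1}$ by
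\[
\gamma(f)\cdot k=\int f\,d\omega_k,\qquad k\in\R_0^{d+1}.
\]
Write $u_\sigma(z)=-2\int\ln|z-x|\,d\sigma(x)$.

\begin{lemma}\label{balanced}
If $f\in\mathcal A$ and $\gamma(f)=0$, then $\V_M(f)=\mathcal W_E(f)$ and $\V_M(f,\chi_j)=0$ for all $j$ and all $M\in\mathcal M$.
\end{lemma}
\begin{proof}
Take any $g\in\mathcal A$ and write $g=-\frac1{2\pi i}\oint g(w)r_w\,dw$ near $E$. By \eqref{cov} and \eqref{finitegap}, for $z$ inside the contour
\[
\V_M(r_z,g)=\frac{g'(z)}2+\frac{\alpha(z)}{\sqrt{\Pi(z)}},
\]
where $\alpha$ is analytic near $E$ and real on the line. The left-hand side is holomorphic off $E$ and is $O(z^{-2})$ at infinity. So it equals $\int r_z\,d\sigma_g$, where $\sigma_g$ is a real measure on $E$ of zero mass and with density $O(|\Pi|^{-1/2})$. Hence $\V_M(\cdot,g)$ is integration against $\sigma_g$ on $\mathcal A$. The derivative of $u_{\sigma_g}$ along $E$ is $2\Re\V_M(r_{x+i0},g)=g'(x)$. Thus $g-u_{\sigma_g}$ is constant on each $E_j$.

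For $g=\chi_j$ the potential of $\sigma_g$ is constant on each component. By positivity of the energy, $\sigma_g=\omega_k$ for some $k$. Therefore $\V_M(f,\chi_j)=\gamma(f)\cdot k=0$. By symmetry this says that $\sigma_f(E_j)=0$. For any $\sigma$ with zero mass on each $E_j$ we have $\int f\,d\sigma=\I(\sigma_f,\sigma)$. So the supremum defining $\mathcal W_E(f)$ is attained at $\sigma_f$ and equals $\int f\,d\sigma_f=\V_M(f)$.
\end{proof}

The next lemma shows that a suitable perturbation moves exactly one particle from $E_j$ to $E_0$. Fix interior points $a_j\in E_j$. For $1\le j\le d$ and $h>0$ put
\[
g_{j,h}(x)=2\ln\left|\frac{x-a_j-ih}{x-a_0-ih}\right|\in\mathcal A.
\]

\begin{lemma}\label{transfer}
For all small $h$ and every asymptotically reflectionless sequence $P_n$ we have, with $g=g_{j,h}$,
\[
\limsup_{n\to\infty}\Big|\int\chi_l\,d(\rho_{P_n^g}-\rho_{P_n})-(\delta_{l0}-\delta_{lj})\Big|\le Ch.
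\]
The constant $C$ depends neither on $h$ nor on the sequence.
\end{lemma}
\begin{proof}
Let $P=P_n$, $\mathcal H=\ran P$ and $\mathcal D=\{F\in\mathcal H:xF\in\mathcal H\}$. For $\Im z=h$ the space $(x-z)\mathcal D$ is the kernel in $\mathcal H$ of the rank one operator $Qr_zP$. By \eqref{comm}, its orthogonal complement in $\mathcal H$ is spanned by a unit vector of the form $\Gamma_{\bar z}u$. Let $\beta_{P,z}$ be the probability measure $|\Gamma_{\bar z}u|^2d\mu$. Then the projection onto $(x-z)\mathcal D$ has the intensity $\rho_P-\beta_{P,z}$.

Put $z=a_j+ih$ and $w=a_0+ih$. For $P^g$ the space $\mathcal D$ is replaced by $e^{g/2}\mathcal D$. The spaces $(x-w)e^{g/2}\mathcal D$ and $(x-z)\mathcal D$ differ by a unimodular factor, so their intensities coincide. This gives the exact identity
\[
\rho_{P^g}-\rho_P=\beta_{P^g,w}-\beta_{P,z}.
\]

The normalization of $u$ reads $u^*\Im M_n(z)u=2h$. For $M\in\mathcal M$ formula \eqref{finitegap} shows that $M(a_j+i0)$ is purely imaginary and bounded, and its determinant is $-1$. So $\Im M(a_j+ih)\ge cI$ for small $h$, uniformly in $M\in\mathcal M$. Hence $|u|^2\le Ch$ for large $n$. Since $\tr\Sigma_n(\T)\le2$, the mass of $\beta_{P,z}$ outside $E_j$ is at most $Ch$. The sequence $P_n^g$ is asymptotically reflectionless by Lemma \ref{tilt}. So the same bound holds for the mass of $\beta_{P^g,w}$ outside $E_0$.
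\end{proof}

\begin{proof}[Proof of Theorem \ref{multicut}]
By Proposition \ref{universal}, along a subsequence the vector $(\oS{\chi_j})_j$ converges, with all exponential moments, to a centred vector $Y$. There are no outliers, so $S_{\chi_j}$ differs from the number of particles in $U_j$ by $o(1)$ in $L_1$. Also $\V_{P_n}(\sum\chi_j)=\V_{P_n}(1-\sum\chi_j)\to0$ by \eqref{HSvar}. Hence $Y$ lies in the lattice of the theorem. Put $\Psi(\gamma)=\ln\E e^{\gamma\cdot Y}$.

\textbf{1. The Gaussian part.} Let $f\in\mathcal A$ and $f_0=f-\chi_{\gamma(f)}$. Then $\gamma(f_0)=0$ and $\mathcal W_E(f_0)=\mathcal W_E(f)$. Consider
\[
\Lambda_n(t,\gamma)=\ln\E_{P_n}\exp\big(t\oS{f_0}+\oS{\chi_\gamma}\big).
\]
By \eqref{derivs}, its second derivatives are covariances for the projections $P_n^{tf_0+\chi_\gamma}$. These are asymptotically reflectionless by Lemma \ref{tilt}. Lemma \ref{balanced} gives $\partial_t^2\Lambda_n\to\mathcal W_E(f)$ and $\partial_t\partial_{\gamma_j}\Lambda_n\to0$, and these derivatives are uniformly bounded. As $\partial_t\Lambda_n(0,0)=0$, we obtain
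\begin{equation}\label{split}
\Lambda_n(t,\gamma)\to\tfrac12t^2\mathcal W_E(f)+\Psi(\gamma).
\end{equation}
The functions $\Lambda_n$ are convex, so their gradients converge as well. By \eqref{derivs},
\begin{equation}\label{means}
\int\chi_l\,d(\rho_{P_n^f}-\rho_{P_n})\to\partial_l\Psi(\gamma(f)),\qquad f\in\mathcal A.
\end{equation}

\textbf{2. The law of $Y$.} Let $\nu_j=(\delta_{l0}-\delta_{lj})_l$, and define $\tau_j\in\R_0^{d+1}$ by $\tau_j\cdot k=\I(\omega_k,\omega_{\nu_j})$. As $h\to0$,
\[
\gamma(g_{j,h})\cdot k=u_{\omega_k}(a_0+ih)-u_{\omega_k}(a_j+ih)\to\tau_j\cdot k.
\]
Apply Lemma \ref{transfer} to the sequence $P_n^{\chi_\gamma}$, use \eqref{means}, and let $h\to0$. We get
\[
\nabla\Psi(\gamma+\tau_j)=\nabla\Psi(\gamma)+\nu_j,\qquad\gamma\in\R_0^{d+1}.
\]
Thus $\E e^{(\gamma+\tau_j)\cdot Y}$ is a constant multiple of $\E e^{\gamma\cdot(Y+\nu_j)}$. By uniqueness of the Laplace transform,
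\[
e^{\tau_j\cdot k}\,\mathbb P(Y=k)=\mathrm{const}_j\cdot\mathbb P(Y=k-\nu_j).
\]
So a shift by $\nu_j$ multiplies the function $e^{\I(\omega_k)/2}\,\mathbb P(Y=k)$ by a positive constant. These shifts generate all translations of the lattice, and \eqref{discrete} follows.

The logarithm of the normalizing sum in \eqref{discrete} is strictly convex in $b$. Hence the condition $\E Y=0$ determines $b$, and the limit does not depend on the subsequence. Formula \eqref{split} with $t=1$ and $\gamma=\gamma(f)$ now proves the theorem for $f\in\mathcal A$.

Finally, by Lemma \ref{balanced} we have $\mathcal W_E(f)\le\V_M(f)\le C\|f\|^2_{H_s}$ on $\mathcal A$. The seminorm $\mathcal W_E^{1/2}$ is lower semicontinuous under uniform convergence, so the bound by $C\|f\|^2_{H_s}$ holds on $H_s$. The theorem extends to $H_s$ by continuity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unitary}]
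The ensemble is determinantal, and $P_n$ is the projection onto polynomials of degree less than $n$ in $L_2(e^{-nV}dx)$. Let $\rho_n'$ be the density of its intensity. We use the following theorem of Totik \cite{To}. If $V$ is continuous and grows as in the corollary, and the equilibrium measure has a continuous positive density near a segment lying in the interior of its support, then $\rho_n'/n$ converges to this density uniformly on the segment. It remains to exclude outliers.

Let $V_*\ge0$ be the difference of the two sides of the Euler--Lagrange inequality. For a polynomial $F$ of degree less than $n$,
\[
|F(x)|^2e^{-nV(x)}\le e^{-nV_*(x)}\sup_E|F|^2e^{-nV}\le e^{o(n)-nV_*(x)}\int|F|^2e^{-nV}dx.
\]
The first inequality is the weighted Bernstein--Walsh inequality \cite[Theorem III.2.1]{ST}. The second follows from the continuity of $V$ and the bound $\sup_I|F|^2\le n^2|I|^{-1}\int_I|F|^2$ on short intervals $I$. Hence $\rho_n'\le e^{o(n)-nV_*}$. The function $V_*$ is continuous and positive off $E$, and it grows faster than $\ln|x|$. So there are no outliers, and the intensities are $\delta_n$-flat with $\delta_n\to0$.
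\end{proof}

\end{document}
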